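\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Pure point spectra of flows on the two-torus]{Pure point spectra of area-preserving flows\\ on the two-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the pure point spectra of smooth ergodic area-preserving flows on the two-torus, a problem going back to Kolmogorov. They are exactly the countable dense subgroups of the real line. Thus every aperiodic ergodic flow with pure point spectrum has a smooth model in dimension two, whatever the number and the arithmetic of its frequencies. The models have one fixed point, and we show that it cannot be avoided in general. We then turn to real-analytic flows without fixed points. Here the pure point spectra, taken as abstract groups, are exactly the countable torsion-free abelian groups which are not cyclic.
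\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

An ergodic flow with pure point spectrum is determined up to isomorphism by its group of eigenvalues, and every countable subgroup of $\RR$ occurs \cite{vN}. This classification does not tell us which of these flows come from differential equations. The simplest phase space on which the question is of interest is the two-torus, and there it goes back to Kolmogorov. He showed that an analytic area-preserving flow on $\TT^2$ without fixed points is conjugate to a linear flow if its rotation number is Diophantine \cite{Kol1}. In \cite{Kol2} he asked which other spectra can appear. He also conjectured that a pure point spectrum of an analytic system has at most as many independent frequencies as the phase space has dimensions.

Later work on surfaces falls into two parts. Without fixed points, Shklover \cite{Shk} obtained weak mixing, and Fayad, Katok and Windsor \cite{FKW} obtained mixed spectrum. The work closest to the present one is that of Guenais and Parreau \cite{GP}. For specially constructed rotation numbers they found smooth flows which are non-trivially isomorphic to translation flows on $\TT^2$ or on solenoids, as well as flows whose Kronecker factor has infinite rank. With fixed points, the known results point away from pure point spectrum. A degenerate fixed point can produce mixing \cite{Koc} and Lebesgue spectrum \cite{FFK}. Recently, Kanigowski, Okunev and Zelada \cite{KOZ} proved weak mixing on the quasi-minimal components whenever the set of fixed points is finite and non-empty and the flow is analytic at its saddles.

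For diffeomorphisms, and hence for flows in dimension three, more is known. Anosov and Katok \cite{AK} realized certain translations of tori of any dimension on surfaces. Banerjee and Kunde \cite{BK} did so analytically, which disproves Kolmogorov's conjecture in that setting. The frequencies in these examples are produced by the construction and are extremely well approximable. See \cite{FK} for the general smooth realization problem, and \cite{OAI} for a recent example of a transformation of zero entropy with no smooth model.

To our knowledge, no smooth surface flow with pure point spectrum and three independent frequencies was known. This article shows that every countable dense subgroup of $\RR$ is the pure point spectrum of a smooth area-preserving flow on $\TT^2$.

A related point of view is due to Lenz, Spindeler and Strungaru \cite{LSS}. They show that pure point spectrum amounts to almost periodicity in the mean of a single generic orbit, and that the eigenvalues can be read off a typical orbit. Such a property is insensitive to what the orbit does during a small fraction of the time. We use this fraction to delay the orbit near a fixed point. The delays are chosen so that the long repeated pieces of the orbit are displaced from one another by almost periods of the prescribed frequencies.

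Section \ref{s:background} recalls what we need from \cite{LSS}. Section \ref{s:periods} contains the estimate which removes all arithmetic conditions (Lemma \ref{l:doubling}). The delay available at a given scale may be too short to reach a good almost period, but the resulting errors are always summable over the scales. In Section \ref{s:towers} we build smooth flows with prescribed delays. The main result, Theorem \ref{t:main}, is proved in Section \ref{s:main}.

The next two sections deal with flows without fixed points. Theorem \ref{t:obstruction} gives an arithmetic restriction on their eigenvalues, so the fixed point in Theorem \ref{t:main} is needed. Theorem \ref{t:analytic} shows that there is no algebraic restriction beyond the obvious ones, even for analytic flows. In particular, Kolmogorov's conjecture fails for the very class of flows studied in \cite{Kol1}. Section \ref{s:application} contains two applications.

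Several ingredients have classical ancestors. Transformations with pure point spectrum were represented by cutting and stacking by del Junco \cite{dJ}. Geometric models of cutting and stacking on non-compact surfaces appear in \cite{AOW}, and slowing down near a fixed point is a device familiar from \cite{Koc,Kat}. Section \ref{s:analytic} uses the approximation by conjugation method of \cite{AK}.

\section{Background on pure point spectrum and the averaged metric}\label{s:background}

In this section we fix notation and relate eigenvalues to almost periods.

\bigskip

We write $\TT=\RR/\ZZ$ and denote the distance to $0$ in $\TT$ by $\|\cdot\|$. Smooth means $C^\infty$. Let $(\Psi_t)$ be a continuous flow on a compact metric space $(M,d)$ with an invariant probability measure $m$. On $\TT^2$, the measure $m$ is always Lebesgue measure. A number $\lambda\in\RR$ is an \emph{eigenvalue} if some non-zero $f\in L^2(m)$ satisfies $f\circ\Psi_t=e^{2\pi i\lambda t}f$ for all $t$. We say that the flow \emph{has pure point spectrum $\Lambda$} if it is ergodic, its eigenfunctions span $L^2(m)$, and its group of eigenvalues is $\Lambda$.

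For a generic point $x$, the \emph{averaged metric} between $x$ and $\Psi_tx$ is
\[
\underline d(t):=\lim_{n\to\infty}\frac1n\int_0^n d(\Psi_sx,\Psi_{s+t}x)\dd s=\int_M d(y,\Psi_ty)\dd m(y).
\]
By \cite[Theorem 2.8]{LSS}, an ergodic flow has pure point spectrum if and only if the set $\{t:\underline d(t)<\eps\}$ of almost periods is relatively dense for every $\eps>0$.

A point $x$ is \emph{Besicovitch almost periodic} if, for each $f\in C(M)$, the function $t\mapsto f(\Psi_tx)$ is a limit of trigonometric polynomials in the seminorm $\limsup_n\frac1n\int_0^n|\cdot|$. Its \emph{frequencies} are the $\lambda$ at which one of these functions has a non-zero Fourier--Bohr coefficient. By \cite[Theorems 3.4 and 3.7]{LSS}, the flow has pure point spectrum $\Lambda$ if and only if it has a generic Besicovitch almost periodic point with set of frequencies $\Lambda$.

For a countable abelian group $\Lambda$, let $K=\Hom(\Lambda,\TT)$ be its compact dual, with Haar probability measure $m_K$. For finite $E\subset\Lambda$ put
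\[
|z|_E:=\max_{\lambda\in E}\|z(\lambda)\|,\qquad z\in K.
\]
If $\Lambda\subset\RR$, define $\iota:\RR\to K$ by $\iota(t)(\lambda)=\lambda t \bmod 1$. The range of $\iota$ is dense. The \emph{Kronecker flow} $z\mapsto z+\iota(t)$ is minimal and has pure point spectrum $\Lambda$.

\begin{lemma}[Almost periods and eigenvalues]\label{l:criterion}
(a) If $\lambda$ is an eigenvalue and $\underline d(t_k)\to0$, then $\|\lambda t_k\|\to0$.

(b) Let $\Lambda\subset\RR$ be a countable subgroup. Let $F:M\to K$ be a Borel map such that, for every $t$, we have $F\circ\Psi_t=F+\iota(t)$ almost everywhere. If $F$ is injective on a Borel set of full measure, then the flow has pure point spectrum $\Lambda$.
\end{lemma}

\begin{proof}
(a) The maps $\Psi_{t_k}$ tend to the identity in measure. Hence $f\circ\Psi_{t_k}\to f$ in $L^2(m)$ for continuous $f$, and by density for all $f$. Apply this to an eigenfunction.

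(b) The measure $F_*m$ is invariant under a dense subgroup of $K$, so it equals $m_K$. An injective Borel map between standard Borel spaces has a Borel range and a Borel inverse. Thus $F$ is an isomorphism onto the Kronecker flow.
\end{proof}

\section{Almost periods across many scales}\label{s:periods}

This section contains two facts about the dual $K$ of a countable abelian group $\Lambda$. The first says that an orbit in $K$ can move far from its own past at only a few scales.

\bigskip

For a finite non-empty $E\subset\Lambda$ and $0<\eta\le1$ put
\[
\omega_E(\eta):=3\,\#E\int_0^\eta\log_2(2/\delta)\dd\delta .
\]
Note that $\omega_E(\eta)\to0$ as $\eta\to0$.

\begin{lemma}[Summability of errors]\label{l:doubling}
Let $z\in K$, and let $N_1,N_2,\dots$ be positive reals with $N_{n+1}\ge3N_n$. With $i,j$ ranging over the integers, set
\[
\delta_n:=\max_{|j|\le N_{n+2}}\ \min_{|i|\le N_n}|(j-i)z|_E .
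\]
If $\{iz:|i|\le N_1\}$ is $\eta$-dense in $K$ for $|\cdot|_E$, then $\sum_n\delta_n\le\omega_E(\eta)$.
\end{lemma}

\begin{proof}
By assumption, $\delta_n\le\eta$ for all $n$. Fix $0<\delta<\eta$ and let $W=\{w\in K:|w|_E<\delta/2\}$. By averaging over translates, some half-open cube of side $\delta/2$ in $\TT^E$ has a preimage in $K$ of measure at least $(\delta/2)^{\#E}$. Differences of points of this preimage lie in $W$. Hence $m_K(W)\ge(\delta/2)^{\#E}$.

Consider the increasing sets $W_n=W+\{iz:|i|\le N_n/2\}$. Suppose that $\delta_n>\delta$, and let $j$ attain the maximum. Then $W_n$ and $jz+W_n$ are disjoint. Both lie in $W_{n+3}$, because $N_{n+2}+N_n/2\le N_{n+3}/2$. So $m_K(W_{n+3})\ge2m_K(W_n)$.

Each residue class modulo $3$ therefore contains at most $\#E\log_2(2/\delta)$ indices $n$ with $\delta_n>\delta$. The claim follows from $\sum_n\delta_n=\int_0^\eta\#\{n:\delta_n>\delta\}\dd\delta$.
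\end{proof}

The second fact is a standard form of Kronecker's theorem. It is used in Section \ref{s:analytic}.

\begin{lemma}[Almost dense circles]\label{l:kronecker}
Let $E\subset\Lambda$ be finite and $\eps>0$. There is a finite set $R(E,\eps)\subset\langle E\rangle\setminus\{0\}$, containing $E\setminus\{0\}$, with the following property. If a homomorphism $\mu:\langle E\rangle\to\ZZ$ has no zero in $R(E,\eps)$, then for every $z\in\Hom(\langle E\rangle,\TT)$ there is $u\in[0,1]$ with $|z+u\mu|_E<\eps$.
\end{lemma}

\begin{proof}
Take a continuous $f\ge0$ on $\Hom(\langle E\rangle,\TT)$ with integral $1$ and support in $\{|\cdot|_E<\eps\}$. Approximate it uniformly within $1/3$ by a trigonometric polynomial. Let $R(E,\eps)$ consist of the non-zero frequencies of this polynomial and of $E\setminus\{0\}$. If $\mu$ has no zero in this set, then $\int_0^1f(z+u\mu)\dd u\ge1/3$ for every $z$.
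\end{proof}

\section{Smooth flows with prescribed delays}\label{s:towers}

In this section we realize a family of cutting and stacking constructions as smooth flows on $\TT^2$. The positions of the columns can be chosen with considerable freedom.

\bigskip

Fix once and for all the number $\alpha=[0;a_1,a_2,\dots]$ with partial quotients $a_n=2^{n^2}$. Let $q_0=1$, $q_1=2$ and $q_{n+1}=a_{n+1}q_n+q_{n-1}$, and put $\beta_n=\|q_n\alpha\|$. Then $q_n\ge2^{n^3/3}$. For $n\geq 1$, the theory of continued fractions gives
\begin{equation}\label{e:cf}
a_{n+1}<\frac{\beta_{n-1}}{\beta_n}<a_{n+1}+1,\qquad
1-\frac1{a_{n+1}}\le q_n\beta_{n-1}\le1,\qquad
\|i\alpha\|\ge\beta_{n-1}\quad(0<i<q_n).
\end{equation}

We choose closed intervals $J_1\supset J_2\supset\cdots$ in $\TT$ of lengths $|J_n|=(1-2^{-n})\beta_{n-1}$. The position of $J_1$ is arbitrary. Put
\[
b_n:=\lfloor|J_n|/\beta_n\rfloor-1,\qquad\text{so that}\quad 7\le a_{n+1}/2-1\le b_n<a_{n+1}.
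\]
Translation by $q_n\alpha$ moves points by $\pm\beta_n$. Let $Z_n$ be the closed subinterval of length $\beta_n$ at that end of $J_n$ for which the adjacent intervals $Z_n+jq_n\alpha$, $0\le j\le b_n$, lie in $J_n$. We take $J_{n+1}$ concentric with $Z_n$.

\begin{definition}[Admissible offsets]
Numbers $0=p_{n,0}<p_{n,1}<\dots<p_{n,b_n}$, $n\ge1$, are admissible offsets if
\[
s_{n,j}:=q_n-(p_{n,j}-p_{n,j-1})\in[\ell_n/8,\ell_n/4]\qquad(1\le j\le b_n),
\]
where $\ell_1:=1/4$ and $\ell_{n+1}:=\frac12\bigl(\ell_n+\sum_js_{n,j}\bigr)$.
\end{definition}

Since $\ell_n$ depends only on the levels below $n$, admissible offsets can be chosen one level at a time. We put
\[
H_n:=q_n-\ell_n,\qquad g_n:=q_n-\tfrac3{16}\ell_n,\qquad r_n:=nq_{n-1}.
\]
The condition at level $n$ says that the gaps $p_{n,j}-p_{n,j-1}$ lie within $\ell_n/16$ of $g_n$.

\begin{lemma}[Room for the gaps]\label{l:room}
For admissible offsets, the ratio $\ell_{n+1}|J_{n+1}|/(\ell_n|J_n|)$ lies in $[1/32,1/4]$, and $32^{-n}q_n\le\ell_n\le4^{-n}q_n$. For $n\ge7$, every number within $3r_n$ of $g_n$ is an admissible gap, and every admissible gap lies in $[H_n+3r_n,q_n]$.
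\end{lemma}

\begin{proof}
We have $1+b_n/8\le2\ell_{n+1}/\ell_n\le1+b_n/4$. Moreover, $b_n+1\le|J_n|/\beta_n\le b_n+2$ and $3/4\le|J_{n+1}|/\beta_n\le1$. This gives the first claim. As $\ell_1|J_1|=\alpha/8\in[1/32,1/16]$ and $1/4\le q_n|J_n|\le1$, the bounds on $\ell_n$ follow. For $n\ge7$ they yield $\ell_n/16\ge2^{n^2-5n-4}q_{n-1}\ge3r_n$, which implies the last sentence.
\end{proof}

\begin{prop}[Smooth towers]\label{p:towers}
Let admissible offsets be given. Then there are a smooth area-preserving flow $(\Psi_t)$ on $\TT^2$ with exactly one fixed point, Borel sets $\cT_n\subset\TT^2$, Borel functions $t_n:\cT_n\to(0,H_n)$ and constants $c_n$ with the following properties.
\begin{itemize}
\item[(a)] The function $t_n$ is uniformly distributed. If $x\in\cT_n$ and $0<t_n(x)+t<H_n$, then $\Psi_tx\in\cT_n$ and $t_n(\Psi_tx)=t_n(x)+t$.
\item[(b)] There are disjoint sets $C_{n,j}\subset\cT_n\cap\cT_{n+1}$, $0\le j<b_n$, of equal measure, whose union $C_n$ has measure $1-O(2^{-n})$, such that
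\[
t_{n+1}=t_n+c_n+p_{n,j}\quad\text{on }C_{n,j}.
\]
\item[(c)] If $x,x'\in C_n$ for all large $n$ and $\liminf_n|t_n(x)-t_n(x')|=0$, then $x=x'$.
\end{itemize}
\end{prop}

We call $\cT_n$ the \emph{tower} and the $C_{n,j}$ the \emph{columns} of level $n$.

\begin{proof}
\emph{Step 1: The delays.} Choose a smooth $\chi_n:\TT\to[0,1]$ which is supported in the interior of $Z_n$, equals $1$ on $J_{n+1}$, and has $k$-th derivative $O_k((2^n/\beta_n)^k)$. Put
\[
\psi_n(y):=\sum_{j=1}^{b_n}s_{n,j}\bigl(\chi_n(y)-\chi_n(y-jq_n\alpha)\bigr),\qquad
w_n(y):=\sum_{j=1}^{b_n}s_{n,j}\sum_{i=1}^{jq_n}\chi_n(y-i\alpha).
\]
The function $\psi_n$ is supported in the interior of $J_n$, has integral $0$, and is at least $-\ell_n/4$. It equals $\sum_js_{n,j}$ on $J_{n+1}$, and it equals $-s_{n,j}$ on $J_{n+1}+jq_n\alpha$ for $1\le j\le b_n$. Moreover,
\begin{equation}\label{e:cob}
\psi_n(y)=w_n(y+\alpha)-w_n(y),\qquad w_n=0\ \text{ on }J_{n+1}.
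\end{equation}
The last assertion follows from \eqref{e:cf}, as $b_nq_n<q_{n+1}$.

\smallskip

\emph{Step 2: The approximating fields.} We construct smooth divergence-free vector fields $X_n$ with positive first component, and closed rectangles $U_1\supset U_2\supset\cdots$ with sides parallel to the axes, such that the following hold.
\begin{itemize}
\item[(I)] Near the circle $\{0\}\times\TT$ we have $X_n=(1,0)$. The orbit of $(0,y)$ first returns to this circle at the point $(0,y+\alpha)$, after time $\varphi_n(y):=1+\sum_{i<n}\psi_i(y)$. We call this piece of orbit the \emph{arc with label $y$}.
\item[(II)] On $U_n$ the field $X_n$ is constant and horizontal. The arc with label $y$ meets $U_n$ if and only if $y\in J_n$. In that case it crosses $U_n$ once, in time $\ell_n$. The time at which it enters does not depend on $y$, and the height at which it enters is an affine function of $y$.
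\end{itemize}
By (I), the area element in the coordinates label and time is $\dd y\dd t$. In particular, $U_n$ has area $\ell_n|J_n|$.

To start, let $X_1(x_1,x_2)=(1,\alpha\rho_1(x_1))$, where $\rho_1$ is smooth, has integral $1$ and is supported in $(1/2,1)$. Let $U_1=[1/8,3/8]\times J_1$.

For the inductive step, fix a smooth $\rho:[0,1]\to[0,2]$, independent of $n$, which vanishes near $0$ and $1$, equals $1$ on $[1/4,3/4]$, and has integral $1$. Rescale the sides of $U_n$ to obtain coordinates $(\xi,\zeta)\in[0,1]^2$, in which $X_n=\ell_n^{-1}\partial_\xi$. Let $y(\zeta)$ be the label of the arc at height $\zeta$, and put $\theta(\zeta)=\psi_n(y(\zeta))/\ell_n$. Define
\[
\Phi(\xi,\zeta):=\Bigl(\xi,\ \zeta+\rho(\xi)\int_0^\zeta\theta\Bigr),\qquad
\Delta:=\det D\Phi=1+\rho(\xi)\theta(\zeta)\ge\tfrac12 .
\]
Then $\Phi$ is a diffeomorphism of $U_n$ which is the identity near the boundary. Set
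\[
X_{n+1}:=\Phi_*(X_n/\Delta)\ \text{ on }U_n,\qquad X_{n+1}:=X_n\ \text{ elsewhere}.
\]
The field $X_n/\Delta$ preserves $\Delta\dd\xi\dd\zeta$, and $\Phi$ sends this measure to $\dd\xi\dd\zeta$. So $X_{n+1}$ is divergence-free. Its first component is positive. Each arc enters and leaves $U_n$ at the same points as before, but the crossing now takes time
\begin{equation}\label{e:cross}
\ell_n\int_0^1\Delta\dd\xi=\ell_n+\psi_n(y).
\end{equation}
This gives (I) for $n+1$. Let
\[
U_{n+1}:=\Phi\bigl([1/4,3/4]\times\{\zeta:y(\zeta)\in J_{n+1}\}\bigr).
\]
On the set in brackets, $\rho=1$ and $\theta$ is the constant $\sum_js_{n,j}/\ell_n$. Hence $U_{n+1}$ is a rectangle and (II) holds for $n+1$, with crossing time $\frac12(\ell_n+\sum_js_{n,j})=\ell_{n+1}$.

\smallskip

\emph{Step 3: Convergence.} The rectangle $U_{n+1}$ is half as wide as $U_n$. By Lemma \ref{l:room}, the ratio of their heights lies in $[1/16,1/2]$. So the $U_n$ shrink to a point $x_*$, and their sides are bounded below by a constant times $16^{-n}$.

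The $k$-th derivative of $\theta$ is $O_k(b_n(2^na_{n+1})^k)$. Since $\Delta\ge1/2$, the $C^k$ norms of $\Phi$, $\Phi^{-1}$ and $1/\Delta$ in the coordinates $(\xi,\zeta)$ are at most $2^{O_k(n^2)}$. Returning to the coordinates of $\TT^2$ costs a factor $O_k(16^{kn})$. Therefore
\[
\|X_n\|_{C^k(U_n)}+\|X_{n+1}\|_{C^k(U_n)}\le\frac{2^{O_k(n^2)}}{\ell_n}\le2^{O_k(n^2)-n^3/3}.
\]
This is summable for every $k$. So $X_n$ converges in $C^\infty$ to a divergence-free field $X$, which vanishes to infinite order at $x_*$. As $X=X_n$ outside the interior of $U_n$, it has no other zero. Let $(\Psi_t)$ be its flow.

\smallskip

\emph{Step 4: The towers.} For $y\in J_n$, let $\sigma_n(y)$ be the point at which the arc with label $y$ leaves $U_n$. Let $I_n=\{y\in J_n:y+q_n\alpha\in J_n\}$, an interval of length $|J_n|-\beta_n$.

Take $y\in I_n$. By \eqref{e:cf}, we have $y+i\alpha\notin J_n$ for $0<i<q_n$. Thus the $X_n$-orbit of $\sigma_n(y)$ next crosses $U_n$ on the arc with label $y+q_n\alpha$. By (II) and \eqref{e:cob}, it reaches $\sigma_n(y+q_n\alpha)$ at time
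\[
\sum_{i=0}^{q_n-1}\varphi_n(y+i\alpha)=q_n+\sum_{i<n}\bigl(w_i(y+q_n\alpha)-w_i(y)\bigr)=q_n .
\]
So it stays outside $U_n$ for $0<t<H_n$, and during this time it is also an orbit of $X$. Put
\[
\cT_n:=\{\Psi_t\sigma_n(y):y\in I_n,\ 0<t<H_n\}.
\]
A point $x\in\cT_n$ determines its coordinates $y=y_n(x)$ and $t=t_n(x)$, as one sees by following its orbit back to $U_n$. The area element is $\dd y\dd t$. This proves (a).

Now take $y\in I_{n+1}$ and follow the orbit of $\sigma_{n+1}(y)$ through $\cT_{n+1}$, where $X=X_{n+1}$. It reaches $\sigma_n(y)$ after a time $c_n$ which does not depend on $y$, because $\psi_n$ is constant on $J_{n+1}$. The labels $y+jq_n\alpha$ with $0\le j<b_n$ lie in $I_n$. So the orbit alternately runs through $\cT_n$, which takes time $H_n$, and crosses $U_n$. By \eqref{e:cross}, the $j$-th crossing takes time $\ell_n-s_{n,j}$. Hence the orbit reaches $\sigma_n(y+jq_n\alpha)$ at time $c_n+p_{n,j}$ for $0\le j\le b_n$. As $b_nq_n<q_{n+1}$, this happens before it returns to $U_{n+1}$. The sets
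\[
C_{n,j}:=\{\Psi_t\sigma_n(y+jq_n\alpha):y\in I_{n+1},\ 0<t<H_n\},\qquad0\le j<b_n,
\]
are thus disjoint subsets of $\cT_n\cap\cT_{n+1}$, and on $C_{n,j}$ we have
\begin{equation}\label{e:coords}
t_{n+1}=t_n+c_n+p_{n,j},\qquad y_n=y_{n+1}+jq_n\alpha .
\end{equation}
Each of them has measure $|I_{n+1}|H_n$. The three numbers $|I_{n+1}|/\beta_n$, $b_n\beta_n/\beta_{n-1}$ and $H_n\beta_{n-1}$ are $1-O(2^{-n})$, and their product is $m(C_n)$. This proves (b).

For (c), choose $n_0\ge7$ with $x,x'\in C_n$ for all $n\ge n_0$. Let $n>n_0$ satisfy $|t_n(x)-t_n(x')|<1$. By Lemma \ref{l:room}, values of $t_n$ on different columns of level $n-1$ differ by more than $1$. So $x$ and $x'$ lie in the same column. By \eqref{e:coords}, the differences of their coordinates are then the same at levels $n-1$ and $n$. Repeating this argument gives
\[
|t_{n_0}(x)-t_{n_0}(x')|=|t_n(x)-t_n(x')|,\qquad\|y_{n_0}(x)-y_{n_0}(x')\|\le|J_n|.
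\]
Both right-hand sides tend to $0$ along a subsequence. Hence $x=x'$.
\end{proof}

\section{Smooth flows with arbitrary pure point spectrum}\label{s:main}

We now choose the offsets among the almost periods of a given group of frequencies. This yields the main result.

\begin{theorem}\label{t:main}
For a subgroup $\Lambda$ of $\RR$, the following assertions are equivalent:
\begin{itemize}
\item[(i)] The group $\Lambda$ is countable and dense.
\item[(ii)] Some smooth area-preserving flow on $\TT^2$ has pure point spectrum $\Lambda$.
\item[(iii)] Some smooth area-preserving flow on $\TT^2$ has a generic Besicovitch almost periodic point with set of frequencies $\Lambda$.
\end{itemize}
In this case the flow can be chosen to have exactly one fixed point.
\end{theorem}

\begin{remark}
The theorem shows that the analyticity assumption in the weak mixing result of \cite{KOZ} cannot be dropped.
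\end{remark}

\begin{proof}
(ii)$\Longleftrightarrow$(iii): This is the result of \cite{LSS} recalled in Section \ref{s:background}.

\smallskip

(ii)$\Longrightarrow$(i): The group $\Lambda$ is countable because $L^2(m)$ is separable. If it is not dense, it lies in $\lambda\ZZ$ for some $\lambda>0$. Then $\Psi_{1/\lambda}$ acts trivially on $L^2(m)$, so it is the identity. Every orbit is then a point or a closed smooth curve. This is impossible, since ergodicity provides a dense orbit.

\smallskip

(i)$\Longrightarrow$(ii): We use two kinds of levels. At sparse levels $n_1<n_2<\cdots$ the offsets stay near a progression $h_k\ZZ$ with $1/h_k\in\Lambda$. This will make the eigenfunctions separate points. At the levels in between we only keep the errors summable.

Enumerate $\Lambda\setminus\{0\}=\{\lambda_1,\lambda_2,\dots\}$. Choose $h_*\in\RR$ such that all $\lambda_ih_*$ are irrational. Then translation by $z_*=\iota(h_*)$ is minimal and uniquely ergodic on $K$.

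At the start of round $k$ we have a finite set $E=E_k\subset\Lambda\setminus\{0\}$, a number $\eps_k\in(0,2^{-k}]$, and a rule which produces admissible offsets at all levels not yet treated. For $k=1$ we take $E_1=\{\lambda_1\}$, $\eps_1=1/2$, $n_0=6$ and the rule $p_{n,j}=jg_n$. Round $k$ consists of Steps 1--3.

\smallskip

\emph{Step 1: Preparations.} Fix an integer $S>2/\eps_k$. Partition $K$ into finitely many cells according to which of the intervals $[i/S,(i+1)/S)$ contain the values $z(\lambda)$, $\lambda\in E$. As $\iota(\RR)$ is dense, there is a function $u:K\to\RR$, constant on each cell, with $u(0)=0$ and
\begin{equation}\label{e:u}
|z+\iota(u(z))|_E<\eps_k\qquad(z\in K).
\end{equation}
Let $L=\max|u|$.

Let $Y(\eta)$ be the closed set of those $z$ for which some $z(\lambda)$, $\lambda\in E$, is at distance at most $\eta$ from $\frac1S\ZZ$. Each $z(\lambda)$ is uniformly distributed in $\TT$. So we can choose $0<\eta_k\le\eps_k$ with $m_K(Y(2\eta_k))<2^{-k}$. Note that
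\begin{equation}\label{e:cell}
z\notin Y(\eta_k)\ \text{ and }\ |z-z'|_E\le\eta_k\quad\Longrightarrow\quad u(z)=u(z').
\end{equation}

Choose $0<\eta'\le\eta_k$ with $\omega_E(2\eta')\le\eta_k/8$. By minimality and unique ergodicity, every large integer $Q$ has two properties. First, $\{iz_*:0\le i<Q\}$ is $\eta'$-dense for $|\cdot|_E$. Second, for every $z\in K$, at most $2^{-k}Q$ of the points $z+iz_*$, $0\le i<Q$, lie in $Y(2\eta_k)$. Fix such a $Q$. The set
\[
V:=\{h\in\RR:|\iota(h)-z_*|_E<\eta'/Q\}
\]
is open and relatively dense. For $h\in V$, the set $\{\iota(ih):0\le i<Q\}$ is $2\eta'$-dense. Moreover, among any $Q$ consecutive integers $j$, at most $2^{-k}Q$ satisfy $\iota(jh)\in Y(\eta_k)$.

\smallskip

\emph{Step 2: The level $n_k$.} Choose $n=n_k>n_{k-1}$ so large that $n\ge Q$, $b_n\ge Q$, $r_n\ge L+1$, and $V$ meets every open interval of length $2r_n$. Apply the current rule at all untreated levels below $n$. This determines $g_n$. Since $V$ is open and $\Lambda$ is dense, there is
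\[
h=h_k\in V\cap(g_n-r_n,g_n+r_n)\quad\text{with}\quad1/h\in\Lambda .
\]
By Lemma \ref{l:room}, we have $H_n+3r_n\le h\le q_n$. Set
\begin{equation}\label{e:special}
p_{n,j}:=jh+u(\iota(jh))\qquad(0\le j\le b_n).
\end{equation}
The gaps lie within $r_n+2L\le3r_n$ of $g_n$, so they are admissible. By \eqref{e:u}, we have $|\iota(p_{n,j})|_E<\eps_k$.

Call the column $C_{n,j}$ \emph{bad} if $\iota(jh)\in Y(\eta_k)$. At most $2^{1-k}b_n$ columns of level $n$ are bad.

\smallskip

\emph{Step 3: The new rule.} For $\nu>n$ put $N_\nu=r_\nu/h$. Then $N_{n+1}\ge n+1>Q$ and $N_{\nu+1}\ge3N_\nu$. Apply Lemma \ref{l:doubling} to $z=\iota(h)$ and this sequence. It gives numbers $\delta_\nu$ with $\sum_{\nu>n}\delta_\nu\le\eta_k/8$.

The rule at a level $\nu>n$ is as follows. For $0\le j\le b_\nu$, let $i_j$ be an integer nearest to $jg_\nu/h$. Then $|i_j|\le2q_{\nu+1}/h\le N_{\nu+2}$. So there are integers $i_j'$ with $|i_j'|\le N_\nu$ and $i'_0=0$ such that
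\begin{equation}\label{e:ordinary}
p_{\nu,j}:=(i_j-i_j')h\quad\text{satisfies}\quad|\iota(p_{\nu,j})|_E\le\delta_\nu .
\end{equation}
We have $|p_{\nu,j}-jg_\nu|\le h/2+r_\nu\le3r_\nu/2$, so the gaps are admissible.

To finish the round, put $E_{k+1}=E_k\cup\{1/h_k,\lambda_{k+1}\}$ and choose $0<\eps_{k+1}\le\eps_k/2$ with
\begin{equation}\label{e:eps}
8\eps_{k+1}h_k\bigl(1+\max_{\lambda\in E_k}|\lambda|\bigr)\le\eta_k/4 .
\end{equation}

\smallskip

\emph{Step 4: The eigenfunctions.} The rounds define admissible offsets at all levels. Let $(\Psi_t)$ be the flow given by Proposition \ref{p:towers}. Write $e_\nu(E)=\max_j|\iota(p_{\nu,j})|_E$. The sum of $e_\nu(E_k)$ over $n_k\le\nu<n_{k+1}$ is at most $\eps_k+\eta_k/8\le2\eps_k$. As the sets $E_k$ increase, we obtain
\begin{equation}\label{e:tail}
\sum_{\nu\ge n_k}e_\nu(E_k)\le4\eps_k .
\end{equation}
The offsets at the levels $n_k<\nu<n_{k+1}$ lie in $h_k\ZZ$. So \eqref{e:ordinary}, \eqref{e:eps} and \eqref{e:tail} for $k+1$ give
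\begin{equation}\label{e:fine}
\sum_{\nu>n_k}e_\nu(E_k)\le\frac{\eta_k}8+4\eps_{k+1}\le\frac{\eta_k}4,\qquad
\sum_{\nu>n_k}e_\nu(\{1/h_k\})\le4\eps_{k+1}.
\end{equation}

Let $M_0$ be the set of points which lie in $C_n$ for all large $n$ and in only finitely many bad columns. It has full measure by the Borel--Cantelli lemma. For $x\in M_0$, the limit
\[
F(x):=\lim_{n\to\infty}\iota\bigl(t_n(x)-c_1-\dots-c_{n-1}\bigr)
\]
exists in $K$, by Proposition \ref{p:towers}(b) and \eqref{e:tail}.

Fix $t\in\RR$. Since $\sum_n|t|/H_n<\infty$, Proposition \ref{p:towers}(a) shows that almost every $x$ satisfies $t_n(\Psi_tx)=t_n(x)+t$ for all large $n$. Hence $F\circ\Psi_t=F+\iota(t)$ almost everywhere.

\smallskip

\emph{Step 5: Injectivity.} Let $x,x'\in M_0$ satisfy $F(x)=F(x')$. Take $k$ large, and let $n$, $h$, $u$, $L$ and $Y$ be as in round $k$. Then $x\in C_{n,j}$ and $x'\in C_{n,j'}$ for some $j,j'$. Put $z=\iota(jh)$ and $z'=\iota(j'h)$, so that $z\notin Y(\eta_k)$. By \eqref{e:special},
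\[
t_{n+1}(x)-t_{n+1}(x')=D+(j-j')h,\quad\text{where}\quad D:=t_n(x)-t_n(x')+u(z)-u(z').
\]
Since $F(x)=F(x')$, the two estimates in \eqref{e:fine} yield
\[
|\iota(D)+z-z'|_{E_k}\le\eta_k/2,\qquad\|D/h\|\le8\eps_{k+1}.
\]
Now $|D|\le H_n+2L\le h-1$, and $8\eps_{k+1}<1/h$ by \eqref{e:eps}. So the only integer that can lie within $8\eps_{k+1}$ of $D/h$ is $0$. Thus $|D|\le8\eps_{k+1}h$.

By \eqref{e:eps}, this implies $|\iota(D)|_{E_k}\le\eta_k/4$, and hence $|z-z'|_{E_k}\le\eta_k$. Then \eqref{e:cell} gives $u(z)=u(z')$. We conclude that
\[
|t_{n_k}(x)-t_{n_k}(x')|=|D|\le\eta_k\le2^{-k}
\]
for all large $k$. By Proposition \ref{p:towers}(c), we have $x=x'$. Lemma \ref{l:criterion}(b) finishes the proof.
\end{proof}

\section{An arithmetic obstruction for flows without fixed points}\label{s:obstruction}

In this section we show that the fixed point in Theorem \ref{t:main} is needed. Without it, the flow is either conjugate to a linear flow or has very long arithmetic progressions of almost periods.

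\begin{theorem}\label{t:obstruction}
Let $\Lambda$ be the group of eigenvalues of a smooth ergodic area-preserving flow on $\TT^2$ without fixed points. Then $\Lambda$ is generated by two elements, or the quotient of any two non-zero elements of $\Lambda$ is rational or a Liouville number.
\end{theorem}

\begin{proof}
Such a flow is smoothly conjugate to the special flow over a rotation of $\TT$ by an irrational $\gamma$, under a smooth function $\varphi>0$ \cite[Chapter 16]{CFS}. Let $c=\int\varphi$. If $\gamma$ is not a Liouville number, Kolmogorov's argument applies. The function $\varphi-c$ is a smooth coboundary, as its Fourier series shows, and so $\Lambda=c^{-1}(\ZZ+\gamma\ZZ)$.

Otherwise there is a sequence of reduced fractions $p/q$ with $q\to\infty$ and $|\gamma-p/q|=O(q^{-N})$ for every $N$. The Fourier coefficients of $\varphi$ decay rapidly. So, along this sequence and uniformly in $y$,
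\[
\sum_{i=0}^{q-1}\varphi(y+i\gamma)=\sum_{i=0}^{q-1}\varphi(y+ip/q)+O(q^2|\gamma-p/q|)=qc+O(q^{-N})
\]
for every $N$. Now fix $N$. For $1\le k\le q^N$, the sum of $\varphi$ over $kq$ steps is $kqc+o(1)$, and $\|kq\gamma\|=o(1)$, uniformly in $k$ and $y$. Hence $\max_{k\le q^N}\underline d(kqc)\to0$.

Let $\lambda\in\Lambda$. By Lemma \ref{l:criterion}(a), for large $q$ we have $\|k\lambda qc\|<1/4$ for all $k\le q^N$. This forces $\|\lambda qc\|\le q^{-N}$. Given non-zero $\lambda,\lambda'\in\Lambda$, let $i,i'$ be the integers nearest to $\lambda qc$ and $\lambda'qc$. Then $|i'|$ is comparable to $q$, and $|\lambda/\lambda'-i/i'|=O(q^{-N})$. As $N$ is arbitrary, the claim follows.
\end{proof}

\begin{remark}
For example, $\ZZ+\sqrt2\,\ZZ+\sqrt3\,\ZZ$ is the pure point spectrum of a smooth area-preserving flow on $\TT^2$, and every such flow has a fixed point. We do not determine exactly which subgroups of $\RR$ occur without fixed points. The next section determines their isomorphism types.
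\end{remark}

\section{Analytic flows without fixed points}\label{s:analytic}

Here we work in Kolmogorov's original class of flows. The frequencies can no longer be prescribed, but the group they form can.

\begin{theorem}\label{t:analytic}
For an abelian group $A$, the following assertions are equivalent:
\begin{itemize}
\item[(i)] The group $A$ is countable, torsion-free and not cyclic.
\item[(ii)] Some real-analytic area-preserving flow on $\TT^2$ without fixed points has pure point spectrum isomorphic to $A$.
\end{itemize}
In particular, each of $1,2,3,\dots,\infty$ occurs as the number of independent frequencies.
\end{theorem}

Let $A$ be as in (i) and put $K=\Hom(A,\TT)$. We approximate the flow by periodic ones. A \emph{stage} consists of
\begin{itemize}
\item a finitely generated subgroup $B\subset A$ of rank at least $\min(2,\operatorname{rank}A)$,
\item homomorphisms $\mu:B\to\ZZ$ and $l:B\to\QQ$, and a number $\tau>0$,
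\item a map $G:\TT^2\to\TT^2$ which is a composition of toral automorphisms and of maps $S_u(v_1,v_2)=(v_1+u(v_2),v_2)$ with real trigonometric polynomials $u$.
\end{itemize}
To a stage we attach the vector field $X=G_*(\tau\partial_1)$, the homomorphism $\lambda=\tau\mu$, and the functions $F_a:\TT^2\to\TT$, $a\in B$, given by
\[
F_a(Gv)=\mu(a)v_1+l(a)v_2\qquad(0\le v_2<1).
\]
The field $X$ is divergence-free and extends to an entire function on $\CC^2$. Its flow increases $F_a$ at the constant rate $\lambda(a)$. Moreover, $F_a$ is additive in $a$. For a map $\widetilde F:\TT^2\to K$ we likewise write $\widetilde F_a(x)=\widetilde F(x)(a)$. Closeness of vector fields will refer to locally uniform convergence on $\CC^2$.

We use two operations on stages.
\begin{itemize}
\item A \emph{shear} replaces $G$ by $G\circ S_u^{-1}$ and $l$ by an integer-valued $l'$. It does not change $X$ or $\lambda$. It changes $F_a\circ G$ by
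\begin{equation}\label{e:shear}
\mu(a)u(v_2)+(l'(a)-l(a))v_2 .
\end{equation}
\item A \emph{tilt} by a positive integer $P$ is defined when $l$ is integer-valued. It replaces $(\mu,l,\tau)$ by $(P\mu+l,\mu,\tau/P)$ and $G$ by $v\mapsto G(Pv_1+v_2,v_1)$. It does not change the $F_a$. It adds $(\tau/P)G_*\partial_2$ to $X$ and $(\tau/P)l$ to $\lambda$. Both terms tend to $0$ as $P\to\infty$.
\end{itemize}

Call a stage \emph{$(E,\eps)$-ready} if $E\subset B$ is finite, $\mu(B)=\ZZ$, and $\mu$ has no zero in the set $R(E,\eps)$ of Lemma \ref{l:kronecker}. In such a stage, for any homomorphism $l':B\to\ZZ$, there is a shear to $l'$ which changes each $F_a$, $a\in E$, by less than $2\eps$ in mean. Indeed, Lemma \ref{l:kronecker} gives a Borel function $u:\TT\to[0,1]$ for which \eqref{e:shear} is within $\eps$ of $0$ for all $a\in E$. It remains to approximate $u$ in $L^1$ by a trigonometric polynomial.

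\begin{lemma}[Inductive step]\label{l:step}
Let an $(E,\eps)$-ready stage, an element $a_*\in A$ and $\delta>0$ be given. Then there are $E'\supset E\cup\{a_*\}$, a number $0<\eps'\le\eps/2$, an $(E',\eps')$-ready stage and a continuous map $\Theta:K\to\TT^2$ with the following properties.
\begin{itemize}
\item[(a)] The new $X'$ and $\lambda'|_E$ are as close to $X$ and $\lambda|_E$ as we wish.
\item[(b)] We have $\int\|F_a'-F_a\|\dd m\le3\eps$ for $a\in E$.
\item[(c)] If a Borel map $\widetilde F:\TT^2\to K$ satisfies $\int\|\widetilde F_a-F'_a\|\dd m\le6\eps'$ for all $a\in E'$, then $\int d(x,\Theta(\widetilde F(x)))\dd m(x)<\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Property (a) is obtained by taking $P$ large in each tilt.

Suppose first that $A$ has rank one. Then $B=\ZZ a$ with $\mu(a)=1$. Shear to $l'=0$ as above, and let $G$ be the resulting map, so that $F_a(Gv)=v_1$. As $A$ is not cyclic, there are $a'\in A$ and arbitrarily large $P$ with $Pa'=a$ and $a_*\in\ZZ a'$. Tilt by $P$, and extend the two homomorphisms to $\ZZ a'$ by giving $a'$ the values $1$ and $1/P$. Then $F'_{a'}(Gv)$ is within $1/P$ of $v_2$. Put $\Theta(z)=G(z(a),z(a'))$ and $E'=E\cup\{a_*,a,a'\}$. By uniform continuity of $G$, property (c) holds for large $P$ and small $\eps'$. The new stage is ready because its $\mu$ is bijective.

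Now let $A$ have rank at least two. We proceed in two steps.

\smallskip

\emph{Step 1: Enlarging the group.} Put $B_1=B+\ZZ a_*$ and $E_1=E\cup\{a_*\}$. Extend $\mu$ to a homomorphism $\bar\mu:B_1\to\QQ$, and choose a positive integer $k$ with $k\bar\mu(B_1)\subset\ZZ$. Choose a surjection $\nu:B_1\to\ZZ$ which is not proportional to $\bar\mu$ and has no zero in $R(E_1,\eps/2)$. In a basis of $B_1$, one can take $\nu=(1,N,N^2,\dots)$ with $N$ large. Let $\Delta$ be a non-zero $2\times2$ minor of the pair $(k\bar\mu,\nu)$ in this basis.

Shear to $l'=\nu|_B$, changing each $F_a$, $a\in E$, by less than $2\eps$ in mean. Then tilt by a large multiple $P$ of $k\Delta$. The resulting homomorphisms extend to $B_1$ as $P\bar\mu+\nu$ and $\bar\mu$.

The first of these maps onto $\ZZ$. Indeed, a prime dividing all its values divides $\Delta$, hence $P/k$, and hence all values of $\nu$. For large $P$ it has no zero in $R(E_1,\eps/2)$. So we have obtained an $(E_1,\eps/2)$-ready stage. We denote it again by $(B,\mu,l,\tau,G)$.

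\smallskip

\emph{Step 2: Separating points.} Choose a basis $e_1,\dots,e_r$ of $B$ with $\mu(e_1)=1$ and $\mu(e_i)=0$ for $i\ge2$. Use it to identify $\Hom(B,\TT)$ with $\TT^r$. Write $z=(z_1,\bar z)$ with $\bar z=(z_2,\dots,z_r)$, and represent $z_2$ in $[0,1)$. By Lemma \ref{l:kronecker} and approximation in $L^1$, there is a real trigonometric polynomial $U$ on $\TT^{r-1}$ with
\begin{equation}\label{e:U}
\int_{\TT^{r-1}}\bigl\|\mu(a)U(\bar z)+(0,\bar z)(a)-l(a)z_2\bigr\|\dd\bar z<\eps\qquad(a\in E_1).
\end{equation}
Define $\Theta(z)=G(z_1-U(\bar z),z_2)$. We regard it as a map on $K$ by restricting characters to $B$.

For a positive integer $N$ put $\gamma_N(v_2)=(v_2,Nv_2,\dots,N^{r-2}v_2)$. Consider the shear with $u=U\circ\gamma_N$, $l'(e_1)=0$ and $l'(e_i)=N^{i-2}$ for $i\ge2$. After this shear,
\[
(F'_{e_1},\dots,F'_{e_r})(Gv)=\bigl(v_1+U(\gamma_N(v_2)),\ \gamma_N(v_2)\bigr).
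\]
Thus $\Theta(F'_{e_1}(x),\dots,F'_{e_r}(x))=x$ for all $x$. Let $E'=E_1\cup\{e_1,\dots,e_r\}$. The map $\Theta$ is uniformly continuous and does not depend on $N$. So we can fix $\eps'\le\eps/2$ such that (c) holds for every $N$.

Only now do we choose $N$. The curves $\gamma_N$ equidistribute in $\TT^{r-1}$ as $N\to\infty$, and the integrand in \eqref{e:U} is Riemann integrable. So for large $N$ the shear changes each $F_a$, $a\in E_1$, by less than $\eps$ in mean. Together with Step 1, this gives (b). For large $N$, the homomorphisms $\mu$ and $l'$ also have no common zero in the finite set $R(E',\eps')$.

Finally, tilt by a large $P$. Then $P\mu+l'$ has no zero in $R(E',\eps')$, and it maps $e_2$ to $1$. So the new stage is $(E',\eps')$-ready.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:analytic}]
(ii)$\Longrightarrow$(i): This follows from Theorem \ref{t:main}.

\smallskip

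(i)$\Longrightarrow$(ii): Start with a stage in which $G$ is the identity, $\tau=1$, $l=0$ and $\mu$ is onto. It is $(\{0\},1)$-ready. Apply Lemma \ref{l:step} repeatedly, with $a_*$ running through $A$ and $\delta=2^{-n}$. This gives $(E_n,\eps_n)$-ready stages with data $X_n$, $\lambda_n$, $F^{(n)}_a$, and maps $\Theta_n$. By (a), we can arrange that $X_n$ converges locally uniformly on $\CC^2$ to a field $X$ with $|X-\partial_1|<1$ on $\TT^2$. We can also arrange that
\[
|\lambda_{n+1}(a)-\lambda_n(a)|\le2^{-n}|\lambda_n(a)|\qquad(a\in E_n),
\]
since $\lambda_n$ has no zero in $E_n\setminus\{0\}$. Then $X$ is analytic and divergence-free and has no zeros. The $\lambda_n$ converge to an injective homomorphism $\lambda:A\to\RR$.

By (b), each $F_a^{(n)}$ converges in mean and almost everywhere. The limits define a Borel map $F:\TT^2\to K$ with $\int\|F_a-F^{(n)}_a\|\dd m\le6\eps_n$ for $a\in E_n$. For fixed $t$, the time-$t$ maps of the $X_n$ preserve $m$ and converge uniformly to the time-$t$ map $\Psi_t$ of $X$. Hence $F_a\circ\Psi_t=F_a+\lambda(a)t$ almost everywhere.

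By (c), we have $\Theta_n(F(x))\to x$ for almost every $x$. So $F$ is injective on a set of full measure. Identify $A$ with $\lambda(A)$ and apply Lemma \ref{l:criterion}(b).
\end{proof}

\section{Applications to torus translations and aperiodic order}\label{s:application}

We close with two consequences of Theorem \ref{t:main}. The first removes, on $\TT^2$, all arithmetic conditions from the smooth realization of torus translations in \cite{AK}.

\begin{coro}
Every ergodic translation of $\TT^n$, $2\le n\le\infty$, is isomorphic to a smooth area-preserving diffeomorphism of $\TT^2$.
\end{coro}

\begin{proof}
Lift the coordinates of the translation vector to real numbers. These are rationally independent, so they freely generate a dense subgroup $\Lambda$ of $\RR$. The given translation is the time-one map of the Kronecker flow of $\Lambda$. Now apply Theorem \ref{t:main}.
\end{proof}

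The second concerns one-dimensional quasicrystals, in the framework of \cite{BL}.

\begin{coro}
Consider an ergodic dynamical system of translation bounded measures on $\RR$ with pure point diffraction. Suppose that its Bragg peaks do not all lie in a cyclic subgroup of $\RR$. Then the system is isomorphic to a smooth area-preserving flow on $\TT^2$.
\end{coro}

\begin{proof}
By \cite{BL}, such a system has pure point spectrum, and its group of eigenvalues is generated by the positions of the Bragg peaks. This group is not cyclic, so it is dense. The claim follows from Theorem \ref{t:main} and von Neumann's isomorphism theorem.
\end{proof}

\end{document}
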